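\documentclass[12pt]{article}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}
\newtheorem{proposition}{Proposition}
\newtheorem{question}{Question}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Ind}{Ind}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}

\title{A biased form of Ryser's conjecture\\ that holds for every $r$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every $r$-partite hypergraph with matching number $\nu$ has a
transversal whose parts $T_1,\dots,T_r$ in the $r$ sides satisfy
\[
|T_1|+|T_2|+2|T_3|+4|T_4|+\dots+2^{r-2}|T_r|\le 2^{r-2}\nu .
\]
The cases $r=2,3$ are the theorems of K\H onig and Aharoni. The bound is half of
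the greedy one, and no pricing of the sides allows a smaller fraction. The same
inequality holds for $r$ matroids.

The proof goes through a biclique cover theorem with prices, extended from
bicliques to all graphs by means of the connectivity $\eta$ of the independence
complex. In particular, every $3$-colored graph is covered by $4\eta$
monochromatic components. This proves a conjecture of Haxell, Narins and Szab\'o
and gives a sharp Hall-type theorem for $4$-partite hypergraphs.

We also show that all classes of a spanning partition of a biclique into $r$
bi-equivalence graphs can have width at least $2^{r-3}/r$. This answers a question
of Chen, Fujita, Gy\'arf\'as, Lehel and T\'oth up to a factor $4r$.
\end{abstract}

\section{Introduction, summary of results.}

A hypergraph is \emph{$r$-partite} if its vertices are divided into sides
$V_1,\dots,V_r$ and each edge has exactly one vertex in each side. The vertices of
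a maximum matching meet all edges, so the transversal number $\tau$ and the
matching number $\nu$ satisfy $\tau\le r\nu$. Ryser's conjecture asserts that
$\tau\le(r-1)\nu$. For $r=2$ this is K\H onig's theorem, and for $r=3$ it was
proved by Aharoni \cite{AH}. For $r=4,5$ Haxell and Scott \cite{HS} obtained
$\tau\le(r-\varepsilon)\nu$. Counterexamples for infinitely many large $r$ were
recently announced in \cite{OA}. One may therefore ask which statement, true for
all $r$, has the theorems of K\H onig and Aharoni as its first two cases.

Write $T_i=T\cap V_i$. Aharoni's proof yields a transversal $T$ with
$|T_1|+|T_2|+2|T_3|\le2\nu$. The extension of this ``biased'' inequality with
coefficients $1,\dots,1,r-1$ was conjectured, and then refuted for every $r\ge4$
by Aharoni, Bar\'at and Wanless \cite{ABW}. Our main result is that a different
continuation of the sequence $1,1,2$ works for all $r$. Call positive numbers
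$w_1,\dots,w_k$ \emph{superincreasing} if $w_j\ge w_1+\dots+w_{j-1}$ for
$2\le j\le k$.

\begin{theorem}\label{ryser}
Let $r\ge2$, let $w_1,\dots,w_{r-1}$ be superincreasing, and let
$w_r=w_1+\dots+w_{r-1}$. Every $r$-partite hypergraph has a transversal $T$ with
$\sum_{i=1}^r w_i|T_i|\le w_r\nu$. In particular, it has one with
\[
|T_1|+|T_2|+2|T_3|+4|T_4|+\dots+2^{r-2}|T_r|\le 2^{r-2}\nu .
\]
\end{theorem}

Think of $w_i$ as the price of a vertex of $V_i$. The vertices of a maximum
matching cost $2w_r\nu$. Thus, as in Ryser's conjecture, the theorem saves the
price of one whole side, and here that is half of the total. In Section
\ref{dual} we show that no prices allow a saving of more than half, and that for
$r=4$ the hypothesis on $w_1,w_2,w_3$ is necessary, up to their order.

The counterexample in \cite{ABW} comes from the bipartite relative of Ryser's
conjecture, posed by Gy\'arf\'as and Lehel. A \emph{biclique} $[X,Y]$ is a complete
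bipartite graph with nonempty vertex classes $X$ and $Y$.

\begin{conjecture}\label{GL}
{\rm (see \cite{CFGLT})} A biclique whose edges are colored with $r$ colors has a
cover by at most $2r-2$ monochromatic components.
\end{conjecture}

Chen, Fujita, Gy\'arf\'as, Lehel and T\'oth \cite{CFGLT} proved this for $r\le5$.
We derive Theorem \ref{ryser} from a priced statement of the same kind, in which
the biclique is replaced by an arbitrary graph.

An \emph{$r$-colored graph} is a union $G=G_1\cup\dots\cup G_r$ of graphs on one
finite vertex set; an edge may have several colors. The \emph{components of color
$i$} are the connected components of $G_i$, isolated vertices included. A
\emph{cover} is a set of such components containing all vertices. Its \emph{cost}
is obtained by charging $w_i$ for each component of color $i$. Let $\Ind(G)$ be the
complex of independent sets of $G$. Let $\eta(G)$ be the least $d\ge0$ with
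$\widetilde H_{d-1}(\Ind(G);\mathbb Z)\ne0$, or $\infty$ if there is none. Then
$\eta(G)=1$ exactly when $G$ has a spanning biclique, and a disjoint union of $n$
bicliques has $\eta=n$.

\begin{theorem}\label{colored}
If the prices $w_1,\dots,w_r$ are superincreasing, then every $r$-colored graph $G$
has a cover of cost at most $(w_1+\dots+w_r)\,\eta(G)$.
\end{theorem}

The usual argument, based on Meshulam's recursion \cite{ME}, gives almost twice
this bound; with unit prices it gives $(2r-1)\eta(G)$ components. We first check
that the constant in Theorem \ref{colored} cannot be lowered. The second example
below is Gy\'arf\'as's extremal coloring for Conjecture \ref{GL} with $r=3$ (see
\cite{CFGLT}), with repeated vertices.

\begin{proposition}\label{sharp}
{\rm (a)} For any positive prices there is an $r$-colored biclique in which every
cover costs at least $w_1+\dots+w_r$.

{\rm (b)} If $0<w_1\le w_2\le w_3$, there is a $3$-colored biclique $G^*$ in which
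every cover costs at least $2w_1+2w_2$.
\end{proposition}

\begin{proof}
(a) Take a star with so many edges of each color that covering the leaves of one
color one at a time is too expensive.

(b) One class of $G^*$ is $\{x,x'\}$. For each ordered pair $(i,j)$ of distinct
colors, the other class has many vertices joined to $x$ in color $i$ and to $x'$ in
color $j$. The nontrivial components are stars centered at $x$ or $x'$, and a
cheapest cover uses only these. Let $I$ and $J$ be the nonempty sets of colors that
it uses at $x$ and at $x'$. There are no distinct colors $i\notin I$ and
$j\notin J$. So either one of $I,J$ contains all three colors and the cost is at
least $2w_1+w_2+w_3$, or $I=J$ has two elements and the cost is at least
$2w_1+2w_2$.
\end{proof}

For three colors these two examples determine the answer for all prices. Let
$\eta_\pi(G)$ be the homotopical version of $\eta(G)$, that is, the largest $d$ (or
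$\infty$) for which $\Ind(G)$ is $(d-2)$-connected. Always $\eta_\pi\le\eta$.

\begin{theorem}\label{three}
{\rm (a)} Let $0<w_1\le w_2\le w_3$. The least $c$ such that every $3$-colored graph
$G$ has a cover of cost at most $c\,\eta(G)$ is
$\max\{w_1+w_2+w_3,\ 2w_1+2w_2\}$.

{\rm (b)} Every $3$-colored graph $G$ has a cover by at most $4\eta_\pi(G)$
components.
\end{theorem}

Applied to line graphs, part (b) says that the matching complex of a $3$-partite
hypergraph has $\eta_\pi\ge\tau/4$. This was conjectured by Haxell, Narins and
Szab\'o \cite[Section 8.2]{HNS2}; see also \cite{NA}. They observed that $\tau/3$
would give Ryser's conjecture for $r=4$, but that $\tau/4$ is the most one can hope
for. The bound has the following purely combinatorial consequence.

\begin{theorem}\label{hall}
Let $\cH_1,\dots,\cH_n$ be $3$-partite hypergraphs with the same sides. If
\[
\tau\Big(\bigcup_{i\in I}\cH_i\Big)>4(|I|-1)
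\qquad\text{for every nonempty } I\subseteq\{1,\dots,n\},
\]
then there are pairwise disjoint edges $e_1\in\cH_1,\dots,e_n\in\cH_n$. For every
$n\ge2$ this fails, even for nonempty $\cH_i$, if $>$ is replaced by $\ge$.
\end{theorem}

Equivalently, this is a condition for matching one side of a $4$-partite
hypergraph. With one side in place of three, the constant is $1$ by Hall's theorem.
With two sides it is $2$ by the theorems of K\H onig and of Aharoni and Haxell
\cite{AHX}. With three sides, Haxell's theorem \cite{HAX} gives $5$. The case $n=2$
of Theorem \ref{hall} is Conjecture \ref{GL} for $r=3$.

Our last result concerns covers in a single color. In the terminology of
\cite{CFGLT}, a \emph{bi-equivalence graph} is a disjoint union of bicliques, and
its \emph{width} is their number. A partition of the edges of a biclique into
bi-equivalence graphs is \emph{spanning} if each of them contains every vertex. Let
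$g(r)$ be the maximum, over spanning partitions with $r$ classes, of the smallest
width of a class. Question 1 of \cite{CFGLT} asks for an estimate of $g(r)$. That
paper proves $g(r)\le2^{r-1}$ using a theorem of Alon \cite{AL}, proves
$g(r)=\Omega(r^{3/2})$, and reports Terpai's improvement to $\Omega(r^2)$. The upper
bound turns out to be close to the truth.

\begin{theorem}\label{width}
For every $r$ we have $g(r)\ge2^{r-3}/r$.
\end{theorem}

Section \ref{form} states a common generalization of Theorem \ref{colored} and its
matroid analogue, and Section \ref{conn} proves it. Theorems \ref{three} and
\ref{width} are proved in Sections \ref{3} and \ref{hom}. In Section \ref{dual} we
pass to hypergraphs and prove Theorems \ref{ryser} and \ref{hall}. Our results do
not decide Ryser's conjecture with equal prices for $r=4,5$, and they add no new
values of $r$ to Conjecture \ref{GL} itself.

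\section{The matroid form, notations.}\label{form}

A \emph{complex} on a finite set $E$ is a nonempty family $K$ of subsets of $E$,
called faces, that is closed under taking subsets. Singletons need not be faces.
For $X,F\subseteq E$ and $\sigma\in K$ put
\[
K[X]=\{\rho\in K:\rho\subseteq X\},\qquad K-F=K[E\setminus F],\qquad
\lk_K\sigma=\{\rho\subseteq E\setminus\sigma:\rho\cup\sigma\in K\}.
\]
We use augmented chain complexes with integer coefficients, \emph{graded by the
number of vertices of a face}. So $H_d(K)$ means $\widetilde H_{d-1}(K;\mathbb Z)$,
and relative groups are indexed in the same way. Let $\eta(K)$ be the least $d$ with
$H_d(K)\ne0$, or $\infty$. Thus $\eta(K)\ge1$ says that $K\ne\{\emptyset\}$. For a
family $P$ of sets, $\Delta P$ is the complex whose faces are the chains of $P$
under inclusion, the empty chain included.

We need four standard facts; for the first three see \cite{BJ1,BJ2}.

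\begin{itemize}
\item[\bf A.] The complex of independent sets of a matroid of rank $k$ has
$\eta\ge k$.
\item[\bf B.] If a graph $G$ has $k$ components, then $\eta(G)\ge k$, because
$\Ind(G)$ is a join of $k$ nonempty spaces.
\item[\bf C.] If $f:P\to P$ preserves inclusion and $f(\rho)\subseteq\rho$ for all
$\rho$, then $\Delta P$ is homotopy equivalent to $\Delta f(P)$. If $P$ consists of
the nonempty faces of $K$, then $\Delta P$ is homeomorphic to $K$.
\item[\bf D.] If a chain complex has a finite filtration in which every successive
quotient has $H_d=0$, then it has $H_d=0$.
\end{itemize}

Let $N$ be a complex on $E$ and $M$ a matroid on $E$ with rank function $\rk$. We
call the pair $(N,M)$ \emph{admissible} if
\begin{equation}\label{adm}
\eta\big((\lk_N\sigma)[X]\big)\ge\rk(X\cup\sigma)-\rk\sigma
\qquad\text{for all }\sigma\in N,\ X\subseteq E\setminus\sigma .
\end{equation}
We use two examples. First, $N$ may be the complex of independent sets of $M$. Then
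$(\lk_N\sigma)[X]$ is a matroid whose rank is the right side of (\ref{adm}), and A
applies.

Second, let $N=\Ind(G)$, and let $\rk X$ be the number of components of $G$ that
meet $X$. Then $(\lk_N\sigma)[X]=\Ind(G')$, where $G'$ is induced by the vertices of
$X$ with no neighbor in $\sigma$. Each component of $G$ that meets $X$ and misses
$\sigma$ contains a component of $G'$, so B applies.

Admissibility passes to links and restrictions. Indeed, let $\sigma\in N$ and
$E'\subseteq E\setminus\sigma$. Condition (\ref{adm}) for the pair
\begin{equation}\label{minor}
\big((\lk_N\sigma)[E'],\ (M/\sigma)|E'\big)
\end{equation}
at a face $\sigma'$ is condition (\ref{adm}) for $(N,M)$ at $\sigma\cup\sigma'$.

\begin{theorem}\label{general}
Let $(N_1,M_1),\dots,(N_r,M_r)$ be admissible pairs on $E$, with rank functions
$\rk_1,\dots,\rk_r$, and let $w_1,\dots,w_r$ be superincreasing. If $n$ is an
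integer and $\eta(N_1\cap\dots\cap N_r)\le n$, then there are sets $F_1,\dots,F_r$
with union $E$ such that
\[
\sum_{i=1}^r w_i\rk_iF_i\le(w_1+\dots+w_r)\,n .
\]
\end{theorem}

Theorem \ref{colored} follows by taking the second example for each $G_i$. The
intersection of the complexes is then $\Ind(G)$, and $F_i$ is covered by
$\rk_iF_i$ components of color $i$.

\section{Connectivity of an intersection.}\label{conn}

We need two lemmas. For $m=k$ the first one is the homological form of the
topological Hall theorem of Aharoni and Berger \cite{AB}, which extends
\cite{AHX,ME}. For larger $m$ it is essentially the matroidal theorem of Wdowinski
\cite{WD} on the space of colorful simplices. We give a short proof of the version
we use.

\begin{lemma}\label{rich}
Let $K$ be a complex and $M$ a matroid on $E$, and let $k\ge1$ and $m$ be integers.
Suppose that $\eta(K-F)\ge m-\rk F$ for every flat $F$ of rank less than $k$. Then
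$P=\{\rho\in K:\rk\rho\ge k\}$ satisfies $\eta(\Delta P)\ge m-k+1$.
\end{lemma}

\begin{proof}
For a flat $F$ let $U_F=\Delta\{\rho\in K:\rho\not\subseteq F\}$. Applying C to the
map $\rho\mapsto\rho\setminus F$ shows that $U_F$ has the homology of $K-F$. Write
$U$ for $U_F$ when $F$ is the flat of rank $0$, so that $\eta(U)\ge m$. If
$1\le\rk F<k$, the exact sequence $H_d(U)\to H_d(U,U_F)\to H_{d-1}(U_F)$ gives
\begin{equation}\label{rel}
H_d(U,U_F)=0\qquad\text{for }d\le m-\rk F .
\end{equation}

Define the \emph{type} of a nonempty face $\rho_1\subset\dots\subset\rho_q$ of $U$
to be the closure of $\rho_1$ in $M$. It is a flat of positive rank. Deleting a
member of the chain keeps or enlarges the type, or leaves the empty chain. Let $Q_F$
be the chain complex generated by the faces of type $F$, in which all other terms of
a boundary are discarded.

\medskip
\noindent{\it Claim:} If $1\le\rk F<k$, then $H_d(Q_F)=0$ for $d\le m-\rk F$.

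\smallskip
We use induction on $\rk F$. The chain complex of the pair $(U,U_F)$ is generated by
the faces whose type is contained in $F$, and $Q_F$ is a subcomplex of it. The
quotient $R$ has a filtration whose successive quotients are the $Q_{F'}$, for the
flats $F'\subsetneq F$ of positive rank. (If $\rk F=1$, then $R=0$.) These flats have
rank at most $\rk F-1$, so induction and D give $H_{d+1}(R)=0$ for $d\le m-\rk F$.
The claim follows from (\ref{rel}) and the exact sequence
$H_{d+1}(R)\to H_d(Q_F)\to H_d(U,U_F)$.

\medskip
In the same way, the chain complex of $(U,\Delta P)$ has a filtration whose
successive quotients are the $Q_F$ with $1\le\rk F\le k-1$. Let $d\le m-k$. The claim
and D give $H_{d+1}(U,\Delta P)=0$, and $H_d(U)=0$ because $d<m$. Hence
$H_d(\Delta P)=0$.
\end{proof}

The second lemma is the main new step. It says that intersecting with a matroid
loses only about half of the connectivity. To prove it we compare the intersection
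with the space of faces of large rank, which are allowed to be dependent.

\begin{lemma}\label{half}
Let $C$ be a complex and $(N,M)$ an admissible pair on $E$, and let $n\ge0$ be an
integer. Suppose that
\begin{equation}\label{hyp}
\eta\big((\lk_C\sigma)[E\setminus F]\big)\ge2n+1-|\sigma|-\rk F
\end{equation}
for every $\sigma\in C\cap N$ and every flat $F\supseteq\sigma$ of rank at most $n$.
Then $\eta(C\cap N)\ge n+1$.
\end{lemma}

\begin{proof}
Put $L=C\cap N$ and $P=\{\rho\in C:\rk\rho\ge n+1\}$. For $\sigma\in L$ put
$P_\sigma=\{\rho\in P:\rho\supseteq\sigma\}$.

\medskip
\noindent{\it Step 1:} $\eta(\Delta P_\sigma)\ge n+1-|\sigma|$ for every
$\sigma\in L$.

\smallskip
We may assume that $|\sigma|\le n$. Let $s=\rk\sigma$, $k=n+1-s\ge1$ and
$m=2n+1-|\sigma|-s$. The map $\rho\mapsto\rho\setminus\sigma$ identifies $P_\sigma$
with the family of faces of $\lk_C\sigma$ that have rank at least $k$ in $M/\sigma$.
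The flats of $M/\sigma$ of rank less than $k$ are the sets $F\setminus\sigma$, where
$F\supseteq\sigma$ is a flat of $M$ of rank at most $n$. Such a flat has rank
$\rk F-s$, and the right side of (\ref{hyp}) equals $m-(\rk F-s)$. So Lemma
\ref{rich} gives $\eta(\Delta P_\sigma)\ge m-k+1=n+1-|\sigma|$.

\medskip
On the disjoint union of $E$ and $P$, define
\[
J=\{\sigma\cup c:\ \sigma\in L,\ c\in\Delta P_\sigma\}.
\]
This is a complex, since $P_\sigma\subseteq P_{\sigma'}$ whenever
$\sigma'\subseteq\sigma$. Its faces with $c=\emptyset$ form the subcomplex $L$.

\medskip
\noindent{\it Step 2:} $H_d(J)=0$ for $d\le n$.

\smallskip
Filter the chain complex of $J$ by $|\sigma|$. Each successive quotient is a direct
sum, over the faces $\sigma\in L$ of one size, of the chain complexes of
$\Delta P_\sigma$ with degrees raised by $|\sigma|$. By Step 1 these have no homology
in degrees at most $n$, and D applies.

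\medskip
\noindent{\it Step 3:} $H_d(J,L)=0$ for $d\le n+1$.

\smallskip
Now filter by $|c|$. Let $c$ be a nonempty chain of $P$ with smallest member $\rho$.
Since $\rho\in C$, the sets $\sigma\subseteq E$ with $\sigma\cup c\in J$ form the
complex $L[\rho]=N[\rho]$. So the summand belonging to $c$ is the chain complex of
$N[\rho]$ with degrees raised by $|c|\ge1$. By (\ref{adm}) we have
$\eta(N[\rho])\ge\rk\rho\ge n+1$. Thus the summand has no homology in degrees at most
$n+1$, and D applies again.

\medskip
The exact sequence $H_{d+1}(J,L)\to H_d(L)\to H_d(J)$ now gives $H_d(L)=0$ for all
$d\le n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
We use induction on $r$. For $r=1$ take $F_1=E$; by (\ref{adm}),
$\rk_1E\le\eta(N_1)\le n$.

Let $r\ge2$, $C=N_1\cap\dots\cap N_{r-1}$ and $W=w_1+\dots+w_{r-1}$. The conclusion
of Lemma \ref{half} fails for $C$ and $(N_r,M_r)$. Hence there are a face
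$\sigma\in N_1\cap\dots\cap N_r$ and a flat $F_r\supseteq\sigma$ of $M_r$, of rank
$t\le n$, such that $E'=E\setminus F_r$ satisfies
\[
\eta\big((\lk_C\sigma)[E']\big)\le2n-|\sigma|-t .
\]
For $i<r$ form the admissible pair (\ref{minor}) from $(N_i,M_i)$, and let $\rk_i'$
be its rank function. The intersection of these $r-1$ complexes is
$(\lk_C\sigma)[E']$. By induction there are sets $F_1,\dots,F_{r-1}$ with union $E'$
such that
\[
\sum_{i<r}w_i\rk_i'F_i\le W(2n-|\sigma|-t).
\]
Also $\rk_iF_i\le\rk_i(F_i\cup\sigma)\le\rk_i'F_i+|\sigma|$ for $i<r$. Therefore
\[
\sum_{i=1}^r w_i\rk_iF_i\le W(2n-t)+w_rt=(W+w_r)\,n-(w_r-W)(n-t).
\]
Since $w_r\ge W$ and $t\le n$, this is at most $(W+w_r)n$.
\end{proof}

For two matroids with equal prices, Theorem \ref{general} follows from the bound
$\eta\ge\nu/2$ of \cite{AB} and the matroid intersection theorem. A related bound for
two matroids with unequal weights is due to Berger and Guo \cite{BG}. The proof above
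uses no min--max theorem, and this is what allows it to be iterated beyond two
matroids.

\section{Three colors.}\label{3}

\begin{proof}[Proof of Theorem \ref{three}(a)]
Raise the third price to $\max\{w_3,w_1+w_2\}$. The new prices are superincreasing,
and their sum is $\max\{w_1+w_2+w_3,2w_1+2w_2\}$. So Theorem \ref{colored} gives the
upper bound. Bicliques have $\eta=1$, so Proposition \ref{sharp} gives the lower
bound.
\end{proof}

For part (b) we use the prices $1,1,2$. By Theorem \ref{colored}, every $3$-colored
graph $G$ has a cover with $t_i$ components of color $i$, where
\begin{equation}\label{112}
t_1+t_2+2t_3\le4\eta(G).
\end{equation}
What remains is the fundamental group. For an edge $e=ab$, let $G*e$ be obtained from
$G$ by deleting $a$, $b$ and all their neighbors. We use the homotopical form of
Meshulam's recursion.

\medskip
\noindent{\bf Theorem (\cite{ME}; in this form \cite[Theorem 1.6]{HNS1}).} {\em For
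every edge $e$ of a graph $G$,
$\eta_\pi(G)\ge\min\{\eta_\pi(G-e),\ \eta_\pi(G*e)+1\}$.}

\begin{lemma}\label{simply}
If a $3$-colored graph $G$ has no cover by eight components, then
$\eta_\pi(G)\ge3$.
\end{lemma}

\begin{proof}
Take a counterexample with the fewest edges. It has no isolated vertex, since
otherwise $\Ind(G)$ would be a cone.

Let $e=ab$ be any edge. The graph $G-e$ has no cover by eight components either, so
$\eta_\pi(G-e)\ge3$. The recursion gives $\eta_\pi(G*e)\le1$. Thus $\Ind(G*e)$ is
empty or disconnected, and $\eta(G*e)\le1$. By (\ref{112}), the vertices of $G*e$ are
covered by components of $G$ with $t_1+t_2+2t_3\le4$. The remaining vertices are
covered by the nontrivial components through $a$ or $b$, of which there are at most
five. At least nine components are needed in all. It follows that $t_3=0$, and that
all three components through $a$ are nontrivial. So every vertex of $G$ has an edge
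of each color, and every $G*e$ is covered by four components of colors $1$ and $2$.

Consider the bipartite multigraph on the components of colors $1$ and $2$ in which
each vertex of $G$ is an edge joining its two components. By K\H onig's theorem there
is a set $X$ of nine vertices of $G$ such that each component of color $1$ or $2$
contains at most one of them.

Let $D$ be a component of color $3$, let $a\in D$, and let $ab$ be an edge of color
$3$. The set $X\setminus D$ is covered by the components of colors $1,2$ through $a$
and $b$, together with the four components covering $G*ab$. Hence
$|X\setminus D|\le8$, and $D$ meets $X$. Now repeat this with $a\in D\cap X$. The
components of colors $1,2$ through $a$ miss $X\setminus D$, so $|X\setminus D|\le6$.
Thus every component of color $3$ contains at least three vertices of $X$. There are
then at most three such components, and they cover $G$, a contradiction.
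\end{proof}

\begin{proof}[Proof of Theorem \ref{three}(b)]
Suppose that a smallest cover has $t$ components, and let $n=\lceil t/4\rceil$. By
(\ref{112}), $\eta(G)\ge n$. For $n\le2$ this is the same as $\eta_\pi(G)\ge n$. For
$n\ge3$ we have $t\ge9$, so $\Ind(G)$ is simply connected by Lemma \ref{simply}, and
the Hurewicz theorem gives $\eta_\pi(G)=\eta(G)\ge n$.
\end{proof}

\section{Homogeneous covering.}\label{hom}

We start from the doubling construction used in \cite{CFGLT} to obtain one class of
width $2^{r-1}$, and allow the order of the colors to vary from branch to branch.

Given $s$ colors, label the binary words of length at most $s-1$ by colors so that
the $s$ prefixes of each word of length $s-1$ get distinct labels. Let $X$ and $Y$ be
two copies of $\{0,1\}^{s-1}$, and give the edge $xy$ the label of the longest common
prefix of $x$ and $y$. We call this a \emph{tree coloring}. A word of length $s-1$
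contributes a single edge. A shorter word $u$ contributes two bicliques, each joining
the extensions of $u0$ in one class to the extensions of $u1$ in the other. Every
vertex lies in exactly one of these bicliques in each color. So a tree coloring is a
spanning partition into $s$ bi-equivalence graphs.

The color of the empty word has width at most two. To get around this we combine
three tree colorings.

\medskip
\noindent{\bf Theorem \ref{width}.} {\em For every $r$ we have $g(r)\ge2^{r-3}/r$.}

\begin{proof}
For $r\le4$ the bound is less than $1$, so let $r\ge5$. Put $s=r-2$,
$d=\lceil r/3\rceil$ and $t=\lceil\log_2d\rceil$. Then $d\le2^t\le2d-2<r$. Also
$d+t\le s$: for $r=5,6$ we have $d+t=3$, and for $r\ge7$ we have
$d+t\le2d-1\le r-2$.

Take three disjoint bicliques $[X_j,Y_j]$, $j=1,2,3$, and give $[X_j,Y_j]$ a tree
coloring with the $s$ colors $j,4,5,\dots,r$. Whenever $\{i,j,k\}=\{1,2,3\}$, join
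$X_i$ to $Y_j$ completely in color $k$. The result is a spanning partition of
$[X_1\cup X_2\cup X_3,\,Y_1\cup Y_2\cup Y_3]$ into $r$ bi-equivalence graphs, and the
components of the three tree colorings remain components.

It remains to choose the labels. Split the $r$ colors into sets $D_1,D_2,D_3$ of size
at most $d$, with $j\in D_j$. In the $j$-th tree, label the words of lengths
$0,\dots,t-1$ with $t$ of its colors outside $D_j$, one color for each length. Assign
a color of $D_j$ to each of the $2^t$ words $u$ of length $t$, using every color of
$D_j$. Label $u$ and its extensions with the remaining $s-t$ colors, one for each
length, so that the color assigned to $u$ comes last. Each color of $D_j$ then labels
at least $2^{s-1-t}>2^{r-3}/r$ words of length $s-1$, and each of these words gives a
component.
\end{proof}

\section{The dual form, transversals of $r$-partite hypergraphs.}\label{dual}

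Let $\cH$ be an $r$-partite hypergraph, possibly with repeated edges. Its line graph
is $r$-colored: two edges are joined in color $i$ if they meet in $V_i$. The
components of color $i$ correspond to the non-isolated vertices of $V_i$, covers
correspond to transversals, and independent sets are matchings. Conversely, the
\emph{dual} of an $r$-colored graph $G$ is the hypergraph whose $i$-th side consists
of the components of color $i$. It has one edge for each vertex of $G$, formed by the
$r$ components through that vertex.

We prove Theorem \ref{ryser} for matroids.

\begin{theorem}\label{matroids}
Let $w_1,\dots,w_r$ be as in Theorem \ref{ryser}. Let $M_1,\dots,M_r$ be matroids on
$E$ whose largest common independent set has size $\nu$. Then there are sets
$F_1,\dots,F_r$ with union $E$ such that $\sum_{i=1}^r w_i\rk_iF_i\le w_r\nu$.
\end{theorem}

\begin{proof}
Let $K$ be the complex of common independent sets of $M_1,\dots,M_{r-1}$. No face of
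$K$ has rank greater than $\nu$ in $M_r$. So the conclusion of Lemma \ref{rich} fails
for $K$, $M_r$ and $m=k=\nu+1$. Hence $M_r$ has a flat $F_r$ of rank $t\le\nu$ with
$\eta(K-F_r)\le\nu-t$. Apply Theorem \ref{general} to the restrictions of
$M_1,\dots,M_{r-1}$ to $E\setminus F_r$. It gives sets $F_1,\dots,F_{r-1}$ with union
$E\setminus F_r$ and $\sum_{i<r}w_i\rk_iF_i\le w_r(\nu-t)$. Adding
$w_r\rk_rF_r=w_rt$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ryser}]
Let $E$ be the set of edges, and let $\rk_iF$ be the number of vertices of $V_i$ used
by the edges in $F$. These are the rank functions of $r$ partition matroids, whose
common independent sets are the matchings. Take $F_1,\dots,F_r$ from Theorem
\ref{matroids}, and let $T_i$ be the set of vertices of $V_i$ used by $F_i$.
\end{proof}

Next we show that Theorem \ref{ryser} is best possible in the two senses mentioned in
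the introduction. Write the dual of the biclique $G^*$ of Proposition \ref{sharp} as
$\cA\cup\cB$, where $\cA$ consists of the two edges belonging to $x$ and $x'$. Every
edge of $\cA$ meets every edge of $\cB$. Part (b) below uses the example of
\cite{ABW}.

\begin{proposition}\label{best}
{\rm (a)} For any positive prices with sum $W$ and any $\nu\ge1$, there is an
$r$-partite hypergraph with matching number $\nu$ in which every transversal costs at
least $W\nu/2$.

{\rm (b)} Let $0<w_1\le w_2\le w_3<w_1+w_2$ and $w_4=w_1+w_2+w_3$. There is a
$4$-partite hypergraph with $\nu=1$ in which every transversal costs more than $w_4$.
\end{proposition}

\begin{proof}
(a) By taking disjoint copies we may assume that $\nu=1$. Fix $v_i\in V_i$ for each
$i$. Call a set $I$ of indices \emph{heavy} if $\sum_{i\in I}w_i>W/2$. For every heavy
$I$ take many edges, each consisting of the $v_i$ with $i\in I$ and of new vertices in
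the other sides. Any two heavy sets meet, so $\nu=1$. A cheapest transversal $T$
contains a vertex of $\{v_i:i\in I\}$ for every heavy $I$. Hence
$\{i:v_i\notin T\}$ is not heavy, and $T$ costs at least $W/2$.

(b) Add to $\cA\cup\cB$ a fourth side with two vertices, one lying on all edges of
$\cA$ and the other on all edges of $\cB$. Now any two edges meet. Neither new vertex
is a transversal by itself, so a transversal containing one of them costs more than
$w_4$. A transversal containing neither costs at least $2w_1+2w_2>w_4$ by Proposition
\ref{sharp}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{hall}]
Let $E$ be the disjoint union of the edge sets of $\cH_1,\dots,\cH_n$, and let $K$ be
its complex of matchings. Let $M$ be the partition matroid on $E$ with classes
$\cH_i$. A flat $F$ of rank less than $n$ is the complement of
$\bigcup_{i\in I}\cH_i$ for some nonempty $I$, and $\rk F=n-|I|$. By (\ref{112}),
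applied to the line graph of this union, $\eta(K-F)>|I|-1$. So
$\eta(K-F)\ge n-\rk F$, and Lemma \ref{rich} with $m=k=n$ gives a matching that meets
every $\cH_i$.

For sharpness take disjoint copies $\cA_j\cup\cB_j$, $1\le j\le n-1$, of
$\cA\cup\cB$, built for unit prices. Here $\tau(\cA\cup\cB)=4$ and $\tau(\cA)=2$, so
$\tau(\cB)\ge2$. Put $\cH_j=\cB_{j-1}\cup\cA_j$, where $\cB_0=\cA_n=\emptyset$.
Disjoint representatives would have $e_1\in\cA_1$, then $e_2\in\cA_2$, and so on,
leaving no choice for $e_n$. Suppose that $I$ consists of $c$ maximal runs of
consecutive integers. Then $\bigcup_{i\in I}\cH_i$ contains $|I|-c$ whole copies. For
each of the $c-1$ gaps between runs it also contains some $\cA_j$ and some $\cB_{j'}$
from two further copies. Its transversal number is therefore at least
$4(|I|-c)+4(c-1)=4(|I|-1)$.
\end{proof}

The same argument gives a Hall-type theorem for $r$-partite hypergraphs $\cH_i$ with
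any superincreasing prices. Disjoint representatives exist if, for every nonempty
$I$, all transversals of $\bigcup_{i\in I}\cH_i$ cost more than
$(w_1+\dots+w_r)(|I|-1)$.

For equal prices the next case is the following. By \cite{CFGLT}, the answer is
positive when $\eta(G)=1$.

\begin{question}
Does every $4$-colored graph $G$ have a cover by at most $6\eta(G)$ components?
\end{question}

\end{document}
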